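\documentclass[12pt]{article}

\usepackage{amsfonts,amsmath,amsthm,amssymb,fullpage}

\newcommand{\R}{\mathbb{R}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}[section]

\title{The $L^p$ to $L^q$ type set of a real analytic hypersurface measure in $\R^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine all pairs $(p,q)$, endpoints included, for which convolution with the surface measure of a real analytic hypersurface in $\R^3$ is bounded from $L^p$ to $L^q$. The answer is a covering condition involving only parallelepipeds. The admissible points $(1/p,1/q)$ form a closed polygon with rational vertices, and restricted weak type estimates imply strong type ones. No convexity, homogeneity or curvature hypothesis is made.
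\end{abstract}

\section{Background and theorem statements}

\subsection{Overview}

Let $f(x,y)$ be real analytic near the origin of $\R^2$ and not identically zero, with
\[ f(0,0)=0 \hskip 1in \nabla f(0,0)=0 \tag{1.1}\]
Let $\phi$ be a bounded nonnegative function that is supported in a small disk $D$ centered at the origin and is bounded below by a positive constant near the origin. Let $\mu$ be the measure $\phi\,dx\,dy$ lifted to the graph of $f$, and put
\[ Tg(z)=g*\mu(z)=\int g\big(z-(x,y,f(x,y))\big)\,\phi(x,y)\,dx\,dy \tag{1.2}\]
The {\it type set} of $\mu$ is the set of $(1/p,1/q)\in[0,1]^2$ such that $T$ is bounded from $L^p(\R^3)$ to $L^q(\R^3)$. It is convex, contains the diagonal, and lies in the region $p\le q$. By duality it is symmetric about the line $1/p+1/q=1$. Our purpose is to find it for every $f$.

Our starting point is the method of Greenblatt [G2]. There one resolves singularities by coordinate changes $(x,y)\mapsto(x,y-k(x))$ and cuts each resulting wedge into dyadic rectangles on which the relevant functions are comparable to monomials. On each rectangle one proves an estimate by comparing the curvature of $k$ with the derivatives of $f$. One then interpolates with the trivial bound and adds. We follow this plan, but we resolve the Hessian determinant of $f$ and some related functions. Each rectangle then satisfies up to six $L^p$ to $L^q$ estimates, and we show that interpolating them is sharp. On the boundary of the type set the resulting bounds are not summable, so we also prove that the pieces are almost orthogonal.

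The question of which singular measures improve $L^p$, and by how much, was raised by Stein [St]. If the Gaussian curvature is nonzero, the type set is the triangle with vertices $(0,0)$, $(1,1)$ and $(3/4,1/4)$, by Strichartz [Str] and Littman [L]. For degenerate surfaces, Oberlin [O2] and Gressman [Gr1] recovered the $L^{4/3}$ to $L^4$ estimate with the affine surface measure in place of $\mu$. For polynomial surfaces, Gressman [Gr2] gave a necessary and sufficient condition on the two lower sides of this triangle. Convex surfaces of finite type were studied in [ISS], and homogeneous polynomials in [FGU] [U].

The closest earlier work concerns mixed homogeneous polynomials. Dendrinos and Zimmermann [DZ] found the interior of the type set for many of them. Schwend [Sc] found the exact restricted weak type region for all of them, which leaves strong type undecided at the vertices. Both papers propose real analytic functions as the next goal. We treat that case, and we obtain strong type at the vertices, which to our knowledge is new even for general mixed homogeneous polynomials. We make no claims about higher dimensions, smooth non-analytic $f$, or the singular weights of [G2].

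\subsection{Motivation for the covering condition}

For $p<q$ we will always write
\[ \rho=\frac1p-\frac1q \hskip .7in a=\frac{1}{\rho q'} \hskip .7in b=\frac{1}{\rho q} \tag{1.3}\]
Thus $a+b=1/\rho$, and $1/p+1/q\ge1$ is equivalent to $b\ge a-1$.

Let $\cB$ be a parallelepiped centered at the origin, and let $\Omega$ be a union of $N$ translates of $\cB$. Then $\Omega+\cB$ has volume at most $8N|\cB|$, and the integral of $T\chi_{\cB}$ over this set is at least $\mu(\Omega)|\cB|$. Hence a restricted weak type $(p,q)$ estimate for $T$ implies the following condition.

\begin{definition}
We say that $\mu$ satisfies the $(p,q)$ covering condition if there is a constant $C$ such that for every parallelepiped $\cB$ and every union $\Omega$ of $N$ translates of $\cB$,
\[ \mu(\Omega)\le C\,N^{1-\frac1q}\,|\cB|^{\frac1p-\frac1q} \tag{1.4}\]
\end{definition}

For $N=1$ this is the usual Knapp condition. Allowing $N>1$ lets one follow curved subsets of the surface. By John's theorem it makes no difference if $\cB$ ranges over symmetric convex bodies. Covering the surface by about $r^{-2}$ cubes of side $r$ shows that (1.4) forces
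\[ a\ge 3/2 \tag{1.5}\]

\subsection{Theorem statements}

\begin{theorem}
If $D$ is sufficiently small, depending only on $f$, then for all $1<p<q<\infty$ with $1/p+1/q\ge1$ the following are equivalent.
\begin{enumerate}
\item $T$ is bounded from $L^p(\R^3)$ to $L^q(\R^3)$.
\item $T$ is of restricted weak type $(p,q)$.
\item $\mu$ satisfies the $(p,q)$ covering condition.
\end{enumerate}
\end{theorem}

When $1/p+1/q<1$ one applies the theorem to $(q',p')$.

\begin{theorem}
If $D$ is sufficiently small, the type set of $\mu$ is a closed convex polygon with rational vertices, and it does not depend on $\phi$. The conclusions of Theorem 1.1 also hold for the surface measure of any compact real analytic surface without boundary in $\R^3$, and its type set is again a closed convex polygon with rational vertices.
\end{theorem}

The sides of the polygon can be computed from the resolution of singularities. They come from (1.5), (4.7) and (4.8).

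\subsection{Examples}

\noindent{\bf Mixed homogeneous polynomials.} By scaling, the operator of [Sc] has the same mapping properties as (1.2). So Theorem 1.1 shows that the restricted weak type estimates of [Sc] are all of strong type. For $f=(y-x^2)^n$, the part of the surface where $|y-x^2|<r$ is covered by about $1/r$ translates of an $r\times r\times r^n$ box. Here (1.4) gives $1+1/q'\ge(n+2)\rho$, which is one of the necessary conditions of [DZ].

\medskip
\noindent{\bf An example that is not mixed homogeneous.} Let $f=(y-x^2)^n+x^m$ with $m>2n\ge4$. The part of the surface where $x\sim r$ and $|y-x^2|<r^{m/n}$ lies in an $r\times r^2\times r^m$ box, so (1.4) gives $\rho\le\frac{m+n}{n(m+3)}$. This part is a thin ribbon along a curve with nonzero torsion. Such ribbons are the reason that an estimate for space curves enters the proof.

\section{Convolution lemmas}

Constants implied by $\lesssim$ and $\sim$ do not depend on the dyadic scales or on the functions being convolved. The symbol $\ll$ means at most a sufficiently small constant times. Functions being convolved are nonnegative. If $\gamma$ parametrizes a surface, we write $T_Ug(z)=\int_Ug(z-\gamma(\xi))\,d\xi$.

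The surfaces and curves below belong to finitely many globally subanalytic families. In such a family the number of connected components of a set is uniformly bounded [DM]. Hence our maps between spaces of equal dimension have bounded multiplicity where their Jacobians are nonzero. By Crofton's formula, our plane curves also have bounded total curvature, and bounded length inside the unit disk. We refer to these facts as {\it finiteness}.

We also use the preparation theorem [LR] [DS]. It says that the domain of a globally subanalytic function of $(t,y)\in\R^n\times\R$ splits into finitely many such sets, on each of which the function is comparable to $a_0(t)|y-\theta(t)|^r$. Here $a_0$ and $\theta$ are globally subanalytic and $r$ is rational.

The first lemma combines the Jacobian argument of [O2] with the testing idea of [Gr2].

\begin{lemma}
Let $\gamma(\xi)=(\xi,f(\xi))$ and $\nn=(-\nabla f,1)$.
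\begin{enumerate}
\item If $\|g\|_r=1$, there is a function $Z$ with $\|Z\|_3\lesssim1$ such that for almost every $z$,
\[ \inf_{\bS\in SL_3(\R)}\int_D g(z-\gamma(\xi))^r\,|\bS\nn(\xi)|\,d\xi\le Z(z) \tag{2.1}\]
\item Suppose that $U\subset D$, $\nu>0$, and $|\{\xi\in U:\nabla f(\xi)\in\cE\}|\le\Lambda|\cE|^\nu$ for all ellipses $\cE$. If $r'=1+3\nu$, then $\|T_U\|_{L^r\to L^{3r}}\lesssim\Lambda^{1/r'}$.
\end{enumerate}
\end{lemma}

\noindent{\bf Proof.} The map $(z,\xi_1,\xi_2,\xi_3)\mapsto(z-\gamma(\xi_i))_{i=1}^3$ has Jacobian $\pm\det(\nn(\xi_1),\nn(\xi_2),\nn(\xi_3))$. Let $d\omega_z=g(z-\gamma(\xi))^rd\xi$, and let $Z_0(z)^3$ be the integral of the absolute value of this determinant against $\omega_z^{\otimes3}$. By finiteness, $\|Z_0\|_3\lesssim1$.

If $\nn$ lies in a plane $\omega_z$-almost everywhere, the infimum in (2.1) is zero. Otherwise John's theorem gives $\bS$ and $t$ with $\int|e\cdot\bS\nn|\,d\omega_z\sim t$ for all unit vectors $e$. Then $\int|\bS\nn|\,d\omega_z\sim t$, and integrating the determinant in one variable at a time gives $Z_0(z)^3\gtrsim t^3$. This proves part 1.

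For part 2, let $t_0=\min_\zeta|\bS(\zeta,1)|$. The set of $\zeta$ with $|\bS(\zeta,1)|\le t$ is an ellipse of area at most $\pi t^2t_0$. Summing over dyadic $t\ge t_0$ gives $\int_U|\bS\nn|^{-3\nu}\lesssim\Lambda$. H\"older's inequality and (2.1) now give $T_Ug\lesssim\Lambda^{1/r'}Z^{1/r}$. \qed

\medskip
Next, let $\gamma(x,y)$ be a parametrized surface and let $\nn=\gamma_x\times\gamma_y$. Let $Q$ and $Q'$ be coordinate rectangles of dimensions $X\times Y$ and $X'\times Y'$, and let $U\subset Q$ and $U'\subset Q'$. The four {\it interaction functions} on $U\times U'$ are
\[ |Q'|X\,\gamma_x(\xi)\cdot\nn(\xi'),\quad |Q'|Y\,\gamma_y(\xi)\cdot\nn(\xi'),\quad |Q|X'\,\gamma_x(\xi')\cdot\nn(\xi),\quad |Q|Y'\,\gamma_y(\xi')\cdot\nn(\xi) \tag{2.2}\]
We call such a function $\Xi$ {\it $\Lambda$-simple in $\xi$} if $|\{\xi\in U:|\Xi(\xi,\xi')|<t\}|\lesssim|Q|t/\Lambda$ for all $\xi'\in U'$ and $t>0$, and similarly for $\xi'$. By finiteness, this holds if $|\Xi|+X|\Xi_x|+Y|\Xi_y|\gtrsim\Lambda$.

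\begin{lemma}
Suppose that one interaction function is $\Lambda_1$-simple in $\xi$, and that one (possibly the same) is $\Lambda_2$-simple in $\xi'$. Then
\[ \|T_Ug\;T_{U'}g'\|_{3/2}\lesssim|Q||Q'|(\Lambda_1\Lambda_2)^{-1/3}\|g\|_{3/2}\|g'\|_{3/2} \tag{2.3}\]
\end{lemma}

\noindent{\bf Proof.} Normalize $g$ and $g'$, and call the two functions $\Xi_1$ and $\Xi_2$. Put $\psi(\xi)=g(z-\gamma(\xi))^{3/2}$ and $\psi'(\xi')=g'(z-\gamma(\xi'))^{3/2}$. Let angle brackets denote integration against $d\xi/|Q|$ on $U$, against $d\xi'/|Q'|$ on $U'$, or both, and put $Z_i(z)=\langle\psi\psi'|\Xi_i|\rangle$.

For fixed $y$, the map $(z,x,\xi')\mapsto(z-\gamma(x,y),z-\gamma(\xi'))$ has Jacobian $\pm\gamma_x(\xi)\cdot\nn(\xi')$. Using finiteness and integrating in $y$ gives $\int Z_i\,dz\lesssim1$ for the first function in (2.2). The other three are handled in the same way.

Fix $z$ and $\xi'$, and let $\chi=|\Xi_1|/\Lambda_1$. For $\lambda>0$, H\"older's inequality gives
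\[ \langle\psi^{2/3}\rangle\le\langle\psi(\lambda+\chi)\rangle^{2/3}\langle(\lambda+\chi)^{-2}\rangle^{1/3}\lesssim\big(\lambda\langle\psi\rangle+\langle\psi\chi\rangle\big)^{2/3}\lambda^{-1/3} \]
Optimizing in $\lambda$ gives Carlson's inequality $\langle\psi^{2/3}\rangle^3\lesssim\langle\psi\rangle\langle\psi\chi\rangle$. Integrating this against $\psi'$ gives $\langle\psi^{2/3}\rangle^3\langle\psi'\rangle\lesssim\langle\psi\rangle Z_1/\Lambda_1$. Multiplying by the symmetric inequality, we obtain
\[ \big(\langle\psi^{2/3}\rangle\langle\psi'^{2/3}\rangle\big)^3\lesssim Z_1Z_2/(\Lambda_1\Lambda_2) \]
Take square roots and integrate in $z$. \qed

\medskip
The next lemma is a substitute for the Cotlar--Stein lemma. Orthogonality arguments of this kind appear in [CDSS] and [Sc].

\begin{lemma}
Let $1<p<q<\infty$ and $c>0$, and let $\{T_i\}$ be a finite family of positive operators with $\|T_i\|_{L^p\to L^q}\lesssim1$. Suppose that one of the following holds, and that it also holds for the adjoints with exponents $(q',p')$.
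\begin{enumerate}
\item Whenever $\|g\|_p=1$, there are sets $E_{i,r}$, $r\ge1$, that are disjoint in $i$ for each $r$, cover $\R^3$ for each $i$, and satisfy $\|\chi_{E_{i,r}}T_ig\|_q\lesssim2^{-c\sqrt r}$.
\item The indices lie in $\mathbb Z^2$, and $\|T_ig\,T_{i'}g\|_{q/2}\lesssim2^{-c|i-i'|}\|g\|_p^2$.
\end{enumerate}
Then $\|\sum_iT_i\|_{L^p\to L^q}\lesssim1$, independently of the number of operators.
\end{lemma}

\noindent{\bf Proof.} Condition 2 implies condition 1. Indeed, enumerate $\mathbb Z^2$ as $\{d_r\}$ with $1+|d_r|\sim\sqrt r$, and let $E_{i,r}$ be the set where $i+d_r$ is the first index $j$ maximizing $T_jg$.

Assume condition 1, and let $\|g\|_p=\|h\|_{q'}=1$. Let $E_{i,r}$ be the sets for $T_ig$ and let $E'_{i,r'}$ be those for $T_i^*h$. Put $g_i=g\chi_{E'_{i,r'}}$ and $h_i=h\chi_{E_{i,r}}$. Up to constants, $\langle T_ig_i,h_i\rangle$ is bounded by each of
\[ \|g_i\|_p\|h_i\|_{q'},\qquad 2^{-c\sqrt r}\|h_i\|_{q'},\qquad 2^{-c\sqrt{r'}}\|g_i\|_p \]
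So it is $\lesssim2^{-c\epsilon(\sqrt r+\sqrt{r'})}(\|g_i\|_p\|h_i\|_{q'})^{1-\epsilon}$. Choose $\epsilon$ so small that $(1-\epsilon)(1/p+1/q')\ge1$. Sum in $i$ by H\"older's inequality, and then sum in $r$ and $r'$. \qed

\medskip
The following estimate goes back to Oberlin [O1]. We include a proof to record its uniformity.

\begin{lemma}
Consider a subanalytic family of curves $\beta:[1,2]\to\R^3$, bounded in $C^5$, with $|\det(\beta',\beta'',\beta''')|\gtrsim1$. Then convolution with $dt$ on $\beta$ is uniformly bounded from $L^{3/2}$ to $L^2$.
\end{lemma}

\noindent{\bf Proof.} We may restrict $t$ to a short interval. By the $T^*T$ argument and symmetry, it suffices to bound convolution with the surface $\gamma(x,y)=\beta(x+y)-\beta(x)$, $y>0$, from $L^{3/2}$ to $L^3$. We have $\gamma_x=y(\beta''+O(y))$ and $\nn=-y(\beta'\times\beta''+O(y))$, with errors bounded in $C^1$. So the $x$ and $x'$ derivatives of $\gamma_x(\xi)\cdot\nn(\xi')$ both have size $yy'$.

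For the pieces $y\sim Y$ and $y'\sim Y'$ with $Y\le Y'$, Lemma 2.2 thus applies with $\Lambda_1=\Lambda_2=YY'^2$. It gives the bound $(Y/Y')^{1/3}$, and Lemma 2.3 completes the proof. \qed

\medskip
The last two lemmas will produce test sets for (1.4). The counting argument in the first is Vitushkin's; see [YC].

\begin{lemma}
Let $\Gamma$ be a surface from one of our families, parametrized by a square of fixed size. Let $I_1$ be the supremum of $|\det(N_1,N_2,N_3)|$, let $I_2$ be that of $|Z_1\cdot N_1|$, and let $I_3$ be that of $|\det(Z_1,Z_2,Z_3)|$. Here the $N_i$ range over all values of $\Gamma_u\times\Gamma_v$, and the $Z_i$ over all values of $\Gamma_u$ and $\Gamma_v$. Suppose that $0<t\le1$, $V>0$, and
\[ V\ge t^{3/2}I_1^{1/2}+t^2I_2+t^3I_3 \tag{2.4}\]
Then $\Gamma$ is covered by $O(1/t)$ translates of a symmetric convex body of volume $O(V)$.
\end{lemma}

\noindent{\bf Proof.} Let $\cB_0$ be the convex hull of the vectors $\pm tZ$, and let $\cB_1=\{e:t|e\cdot N|\le V\text{ for all }N\}$. Then $\cB_0\subset\cB_1$. Choosing triples with maximal determinant shows that $|\cB_0|\lesssim t^3I_3\le V$ and $|\cB_1|\gtrsim(V/t)^3/I_1\ge V$. So there is a symmetric convex body $\cB$ between the two with $|\cB|\sim V$. After a linear map making $\cB$ comparable to the unit ball, we have $|\Gamma_u|+|\Gamma_v|+|\Gamma_u\times\Gamma_v|\lesssim1/t$. The surface then has diameter and area $O(1/t)$.

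By averaging, some translate of the unit cubic grid has lines that meet the surface in only $O(1/t)$ points. The surface meets $O(1/t)$ planes of the grid, each in $O(1)$ components by finiteness. A cube that meets the surface either contains all of it, or has an edge that meets it, or has a face containing a whole component of a plane section. So there are $O(1/t)$ such cubes. \qed

\begin{lemma}
Let $G(u,v)$ be a map into $\R^2$ that is bounded in $C^3$, with $|G_u(w_0)|\gtrsim1$. Suppose that $|\det(G_u,G_v)|\lesssim\sigma$ and $|\det(G_u,G_{uu})|\lesssim\kappa$. Then on a square of fixed size about $w_0$, any set of values of $G$ of diameter $O(t)$ has convex hull of area $O(t(\sigma+\kappa t^2))$.
\end{lemma}

\noindent{\bf Proof.} Rotate so that $|\partial_uG_1|\sim1$ near $w_0$, and write $G_2=\psi(G_1,v)$. Then $|\partial_2\psi|\lesssim\sigma$ and $|\partial_1^2\psi|\lesssim\kappa$. So the set lies within $O(\sigma+\kappa t^2)$ of a line. \qed

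\section{Resolution of singularities in two dimensions}

We use the following part of Theorem 2.2 of [G1], which is also Theorem 3.1 of [G2].

\begin{theorem}
Let $S_1,\dots,S_j$ be real analytic near the origin, none identically zero. Up to a null set, a neighborhood of the origin is a finite union of wedges. After reflections in the axes and in the line $y=x$, each wedge is the image under $(x,y)\mapsto(x,\pm y+k(x))$ of a set
\[ D'=\{(x,y):0<x<x_0,\ g_1(x)<y<g_2(x)\} \]
Here $k$, $g_1$ and $g_2$ are convergent Puiseux series. Either $k(x)=p_0x$, or $k(x)=p_0x+lx^s+\cdots$ with $l\ne0$ and $s>1$. We have $g_2\sim x^{m_2}$ with $m_2\ge1$, and either $g_1=0$ or $g_1\sim x^{m_1}$ with $m_1>m_2$. On $D'$ each $|S_i(x,\pm y+k(x))|$ is comparable to a monomial $x^ry^n$, with $r\ge0$ rational and $n\ge0$ an integer.
\end{theorem}

We apply this to the nonzero functions among
\[ H=f_{xx}f_{yy}-f_{xy}^2,\qquad f_y,\qquad f_{yy},\qquad f_{xy}f_{yyy}-f_{xyy}f_{yy} \tag{3.1}\]
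and their analogues with $x$ and $y$ exchanged. Fix a wedge. After a linear change of variables in $\R^3$, which preserves the functions (3.1) up to sign, we may assume that the sign is $+$ and that $p_0=0$. If $k=0$ we read $x^s$ as $0$. Put
\[ F(x,y)=f(x,k(x)+y)\hskip .7in \gamma(x,y)=(x,\,k(x)+y,\,F(x,y)) \]
We cover $D'$ near the origin by the dyadic rectangles $Q=[X,2X]\times[Y,2Y]$ with $X\le X_0$ and $cX^{m_1}\le Y\le c^{-1}X^{m_2}$. There is no lower bound on $Y$ if $g_1=0$. We write $U_Q=Q\cap D'$ and $T_Q=T_{U_Q}$.

\subsection{Normalizing a rectangle}

Let $S$ be a convergent series in $y$ and a fractional power of $x$, possibly multiplied by a negative power of $x$. Let $S^*$ be the maximum of $X^rY^n$ over the monomials $x^ry^n$ occurring in $S$. For a rescaling $\mathsf S(u,v)=\lambda S(Xu,Yv)$, put $\|\mathsf S\|=|\lambda|S^*$. As $X,Y\to0$, the terms that are not on compact faces of the Newton polygon of $S$ contribute $o(\|\mathsf S\|)$ to $\mathsf S$ and to each of its derivatives on $[1/2,3]\times[0,3]$; compare [PS]. So for small $X_0$ we have the following two facts.

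\smallskip
\noindent(N1) Each derivative of $\mathsf S$ is $O(\|\mathsf S\|)$, and $\sup|\mathsf S|\gtrsim\|\mathsf S\|$ on each square of a fixed size. In particular, $\|\mathsf S\mathsf S'\|\sim\|\mathsf S\|\|\mathsf S'\|$. If $S$ comes from (3.1), then $|\mathsf S|\sim\|\mathsf S\|$ on $U_Q$.

\smallskip
\noindent(N2) If $\|\mathsf S_v\|\ll\|\mathsf S\|$, then $S^*$ is a fixed power of $X$ and $|\mathsf S|\sim\|\mathsf S\|$ everywhere. If $\|\mathsf S_u\|\ll\|\mathsf S\|$, then $S^*$ is a fixed power of $Y$.

\smallskip
For each $Q$ define
\[ W=\max(Y,X^s),\qquad \delta=Y/W,\qquad L=F^*+WF_y^*,\qquad J=XWL \tag{3.2}\]
Note that $J\delta=|Q|L$. Dividing the three coordinates of $\gamma(Xu,Yv)$ by $X$, $W$ and $L$ gives
\[ \Gamma(u,v)=(u,\,K(u)+\delta v,\,\Phi(u,v)) \]
Here $K$ and $\Phi$ have bounded derivatives, and $|K''|\sim1$ if $\delta<1$. Put
\[ P=\Phi_v/\delta,\quad A=\Phi_{uu}-K''P,\quad B=P_u,\quad C=P_v,\quad G=(\Phi_u-K'P,\,P) \]
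Then $G$ is $\nabla f$ rescaled, and $\Gamma_u\times\Gamma_v=\delta(-G,1)$. One computes that
\[ A_v=\delta B_u-K''C,\quad B_v=C_u,\quad G_u=(A-K'B,\,B),\quad G_v=(\delta B-K'C,\,C) \tag{3.3}\]
We will need four determinants:
\begin{align*}
h&=\det(G_u,G_v)=AC-\delta B^2 & \kappa_1&=\det(G_u,G_{uu})=AB_u-A_uB+K''B^2\\
\kappa_2&=\det(G_v,G_{vv}) & \tau_1&=\det(\Gamma_u,\Gamma_{uu},\Gamma_{uuu})=K''A_u-K'''A+K''^2B
\end{align*}
The functions $h$, $P$, $C$ and $\kappa_2$ are rescalings of those in (3.1). Put $\sigma=\|h\|$. By (1.1), $F_y$ has no constant term and $F(x,0)=O(x^2)$. So $\|P\|\sim\|B\|+\|C\|$ and $\|\Phi\|\lesssim\|\Phi_{uu}\|+\|P\|$. Together with (3.2) and (3.3), this gives
\[ \|A\|+\|B\|+\|C\|\sim1,\qquad\text{and}\qquad \|C\|\lesssim\|A\|+\delta\|B\|\ \text{ if }\delta<1 \tag{3.4}\]

\subsection{The types of rectangles}

Fix a small $\eta$ and then a large $M$, both depending only on $f$ and the wedge. Constants may depend on $\eta$ and $M$, except in estimates that display them. We assign to each $Q$ a type and three numbers $\ell,\kappa,\tau\lesssim1$. Each of these numbers is zero unless we say otherwise.

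\medskip
\noindent{\bf Type 0.} $\|C\|<\eta^4$ and $\delta\|B\|\ge\eta$.

Here $\sigma\gtrsim\eta^2$, so $\sigma\sim\delta\sim1$.

\medskip
\noindent{\bf Type I.} $\|C\|\ge\eta^4$ and $\delta\ge\eta^{12}$.

Put $\ell=1$. Put $\kappa=\|\kappa_2\|$ if $\|\kappa_2\|\ge M\sigma$.

\medskip
\noindent{\bf Type II.} $\|C\|\ge\eta^4$ and $\delta<\eta^{12}$.

By (3.4), $\|A\|\gtrsim\eta^4$, so $\sigma\gtrsim\eta^8$. Hence $|h|\sim|A|\sim|C|\sim1$ on $U_Q$. Put $\ell=1$. Put $\tau=\|\tau_1\|$ if $\|\tau_1\|\ge M\delta$.

\medskip
\noindent{\bf Type III.} $\|C\|<\eta^4$ and $\delta\|B\|<\eta$.

By (3.3), $A_v$, $B_v$ and $G_v$ are $O(\eta)$ together with their derivatives. By (3.4) and (N2), $|G_u|\gtrsim1$ everywhere, independently of $\eta$. There are two subtypes.

{\it Type IIIa}: $\|A\|\ge\eta^{1/2}$. Then $|A|\sim1$ by (N2). Put $\ell=1$. Put $\kappa=\|\kappa_1\|$ if $\|\kappa_1\|\ge M\sigma$, and put $\tau=\|\tau_1\|$ if $\|\tau_1\|\ge M\delta$.

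{\it Type IIIb}: $\|A\|<\eta^{1/2}$. Then $|B|\sim1$ and $\delta\lesssim\eta$, so $|\kappa_1|\sim|\tau_1|\sim1$. Put $\kappa=\tau=1$. We claim that
\[ \text{either }\ |A|\sim\|A\|\gtrsim\delta^{1/2}\ \text{ on }U_Q,\qquad\text{or }\ \|A\|^2\lesssim\delta\sim\sigma \tag{3.5}\]
If $\sigma\ll\delta$ or $\sigma\gg\delta$, then $\|A\|\|C\|\sim\sigma+\delta$, and $|AC|\sim\sigma+\delta$ on $U_Q$. With (3.4), this gives the first alternative. If $\sigma\sim\delta$ and $\|A\|\gg\delta^{1/2}$, then $\|C\|\lesssim\delta/\|A\|$. So $\|A_v\|\ll\|A\|$, and (N2) gives the first alternative again. In these cases put $\ell=\|A\|$. In the remaining case the second alternative holds, and $\ell=0$.

\begin{lemma}
If $\tau\ne0$, then $|K''|\sim1$ and $|\tau_1|\sim\tau$ everywhere, and $J\tau$ is comparable to a fixed power of $X$. Suppose that $Q$ has type III. Then $L$ is comparable to a fixed power of $X$. If also $\kappa\ne0$, then $|\kappa_1|\sim\kappa$ everywhere, and $F_y^*$ and $\tilde\kappa=\kappa L^2/(XW)$ are comparable to fixed powers of $X$.
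\end{lemma}

\noindent{\bf Proof.} Since $\tau_1=K''\Phi_{uuu}-K'''\Phi_{uu}$ and $\Phi_{uv}=\delta B$, we have $\|\partial_v\tau_1\|\lesssim\delta$. So (N2) gives the first statement.

In type III, let $x^d$ and $x^n$ be the leading powers of $F(x,0)$ and $F_y(x,0)$, reading them as $0$ if these functions vanish. Since $YF_y^*\lesssim\eta L$ and $WYF_{yy}^*\lesssim\eta^4L$, we have, independently of $\eta$,
\[ L\sim X^d+X^{s+n} \tag{3.6}\]
Write $G_v=\lambda G_u+\lambda'G_u^\perp$. Then $\lambda=O(\eta)$ and $\lambda'=O(\sigma)$, together with their derivatives. Differentiating $\kappa_1$ gives
\[ \partial_v\kappa_1=3\lambda_u\kappa_1+\lambda\,\partial_u\kappa_1+O(\sigma) \tag{3.7}\]
So (N2) applies to $\kappa_1$ when $\kappa\ne0$, which proves the statements about $\kappa_1$ and $\tilde\kappa$.

It remains to check that $\|C\|\ll\|B\|$ when $\kappa\ne0$, since (N2) then applies to $P$. This is clear in type IIIb. In type IIIa we have $\kappa\lesssim\|B\|$. So $\eta^{1/2}\|C\|\lesssim\sigma+\delta\|B\|^2\lesssim(M^{-1}+\eta)\|B\|$. \qed

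\section{The key estimates}

We attach six exponent pairs $(a_i,b_i)$ and six numbers $v_i$ to each $Q$. The pair $(p_i,q_i)$ corresponds to $(a_i,b_i)$ through (1.3), and $\rho_i=1/(a_i+b_i)$.
\[
\begin{array}{c|cccccc}
i&1&2&3&4&5&6\\ \hline
(a_i,b_i)&(\frac32,\frac12)&(2,1)&(\frac32,\frac32)&(\frac52,\frac12)&(3,3)&(4,2)\\[2pt]
(p_i,q_i)&(\frac43,4)&(\frac32,3)&(\frac65,2)&(2,6)&(\frac32,2)&(2,3)\\[2pt]
v_i/J&\delta^{3/2}\sigma^{1/2}&\delta\ell&\delta^{3/2}\kappa^{1/2}&\delta^{3/2}\kappa^{1/2}&\tau&\tau
\end{array}
\]
For $0<\alpha,\beta\le1$ put
\[ V_Q(\alpha,\beta)=\max_i\,v_i\,\alpha^{a_i}\beta^{b_i} \tag{4.1}\]
The first two exponent pairs are the ones used in [DZ] and [Sc]. The third and fourth measure the bending of the image of $\nabla f$, which also underlies the ``twisted cases'' of [Sc].

\begin{theorem}
If $v_i\ne0$, then
\[ \|T_Q\|_{L^{p_i}\to L^{q_i}}\lesssim|Q|\,v_i^{-\rho_i} \tag{4.2}\]
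\end{theorem}

\noindent{\bf Proof.} The estimates for $i=3,4$ are dual to each other, as are those for $i=5,6$.

\medskip
\noindent{\bf Case 1.} $i=1$.

The right side of (4.2) is $(H^*)^{-1/4}$. By finiteness, Lemma 2.1 applies with $\nu=1$ and $\Lambda\sim1/H^*$.

\medskip
\noindent{\bf Case 2.} $i=4$.

A plane curve $\zeta(t)$ from one of our families that lies in an ellipse $\cE$ satisfies $\int|\det(\zeta',\zeta'')|^{1/3}dt\lesssim|\cE|^{1/3}$. To see this, map $\cE$ to the unit disk. The integral becomes that of the cube root of the curvature with respect to arclength, and this is bounded by H\"older's inequality and finiteness.

Apply this to $\nabla f$ along the horizontal lines of $U_Q$ in type III, or the vertical lines in type I. With $\tilde\kappa=\kappa L^2/(XW)$, we obtain
\[ |\{\xi\in U_Q:\nabla f\in\cE\}|\lesssim|Q|\,(|\cE|/\tilde\kappa)^{1/3} \tag{4.3}\]
Since $v_4^2=|Q|^3\tilde\kappa$, Lemma 2.1 with $\nu=1/3$ gives (4.2).

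\medskip
\noindent{\bf Case 3.} $i=5$.

We have
\[ (\Phi_{uu}/K'')_u=\tau_1/K''^2 \tag{4.4}\]
So for fixed $v$, the function $\Phi(u,v)$ differs from a combination of $1$, $u$ and $K(u)$ by $O(\tau)$ in $C^5$. Subtract this combination and divide the third coordinate by $\tau$. Then apply Lemma 2.4, and use Minkowski's inequality in $v$.

\medskip
\noindent{\bf Case 4.} $i=2$.

We use Lemma 2.2 with $Q'=Q$, after cutting $Q$ into boundedly many rectangles of small relative size. By symmetry, it is enough to find an interaction function that is $|Q|L\ell$-simple in one variable. In type I we use $\gamma_y(\xi)\cdot\nn(\xi')=F_y(\xi)-F_y(\xi')$, noting that $Y^2|F_{yy}|\sim L$.

In the other types, write $w=(u,v)$ and $w'=(u',v')$ for the normalized coordinates of $\xi$ and $\xi'$. Then $|Q|X\gamma_x(\xi')\cdot\nn(\xi)=|Q|L\,\varphi$, where
\[ \varphi=\Phi_u(w')-\Phi_u(w)-\Delta\,P(w),\qquad \Delta=K'(u')-K'(u) \]
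Its derivatives are
\[ \nabla_w\varphi=-(A+\Delta B,\ \delta B+\Delta C)(w),\qquad \partial_{u'}\varphi=\Phi_{uu}(w')-K''(u')P(w) \tag{4.5}\]
In types II and IIIa, $|\partial_u\varphi|\gtrsim1$ when $|u-u'|$ is small, and we are done.

In type IIIb, let $w\in U_Q$ and $w'\in[1,2]\times[0,2]$. We show that
\[ \text{if }\ \delta|v-v'|\ll\ell^2,\ \text{ then $\varphi$ is $\ell$-simple in each variable} \tag{4.6}\]
Regard $\varphi$ as a function of either $u$ or $u'$. Recall that $|A(w)|\sim\ell$ and $|B|\sim|\tau_1|\sim1$. By (4.4) and (4.5), the first derivative of $\varphi$ can be $\ll\ell$ only when $|u-u'|\sim\ell$. For $|u-u'|\lesssim\ell$ the second derivative has size $\sim1$. Since $\varphi=O(\delta|v-v'|)$ when $u=u'$, Taylor's formula shows that $|\varphi|\gtrsim\ell^2$ wherever the first derivative is $\ll\ell$.

Such points fill a set of length $O(\ell)$, and they meet $\{|\varphi|<t\}$ only if $t\gtrsim\ell^2$. By finiteness, the rest of $\{|\varphi|<t\}$ has length $O(t/\ell)$. This proves (4.6). As $\ell^2\gtrsim\delta$, its hypothesis holds on each of our small rectangles. \qed

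\medskip
The next theorem shows that nothing is lost by interpolating these estimates.

\begin{theorem}
Suppose that $1<p<q<\infty$, $1/p+1/q\ge1$, and $\mu$ satisfies the $(p,q)$ covering condition. Then for all $Q$ sufficiently near the origin and all $0<\alpha,\beta\le1$,
\[ |Q|\,\alpha^{1/q'}\beta^{1/q}\lesssim V_Q(\alpha,\beta)^\rho \tag{4.7}\]
Moreover, there is a rational $c_0>0$, independent of $p$ and $q$, such that if $\tau\ne0$ then
\[ |Q|\,(\tau/\delta)^{c_0}\lesssim(J\tau)^\rho \tag{4.8}\]
\end{theorem}

\noindent{\bf Proof.} We begin with (4.8). The Newton polygon of $F_y$ has finitely many vertices. So there is an integer $n_0$ such that $|P|\lesssim\lambda^{n_0}$ for $0\le v\le\lambda$ whenever $1\le\lambda\lesssim1/\delta$. By (4.4), the part of $\Gamma$ with $1\le u\le2$ and $0\le v\le\lambda$ lies within $O(\tau+\delta\lambda^{n_0+1})$ of a plane. Take $\lambda=(\tau/\delta)^{1/(n_0+1)}$. The corresponding part of the surface has measure $\sim\lambda|Q|$ and lies in one parallelepiped of volume $O(J\tau)$. This gives (4.8).

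We turn to (4.7). The function $\beta V_Q(\alpha,\beta)$ is symmetric and $b+1\ge a$, so it suffices to treat $\alpha\le\beta$. By (1.4), it is then enough to cover a part of the surface of measure $\sim\beta|Q|$ by $O(\beta/\alpha)$ translates of a body of volume $O(V_Q(\alpha,\beta))$. We use Lemma 2.5 with $t=\alpha/\beta$. The part that we cover need not lie in the wedge.

\medskip
\noindent{\bf Case 1.} $Q$ has type II or III, $\delta<1$, and $\beta\ge\delta^{1/2}$.

Fix $w_0=(u_0,v_0)\in[1,2]^2$. Take the arc $|u-u_0|\le c\beta$, $|v-v_0|\le c$, parametrized by $((u-u_0)/\beta,v)$. By shears of $\R^3$, which do not change $A$, $B$, $C$ or the four determinants, we arrange that $K'(u_0)=0$ and $G(w_0)=0$. Put $\ell_1=\|A\|+\beta\|B\|$. By (3.4), on the arc we have
\[ |K'|\lesssim\beta,\qquad|P|\lesssim\beta\|B\|+\|C\|\lesssim\ell_1,\qquad|\Phi_{uu}|\lesssim\ell_1,\qquad|\Phi_u|\lesssim\beta\ell_1 \]
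The tangent vectors are $\beta(1,K',\Phi_u)$ and $\delta(0,1,P)$, and their cross product is $\beta\delta(-G,1)$. Hence $I_2\lesssim\beta^3\delta\ell_1$.

Next, subtract $(\Phi_{uu}/K'')(w_0)$ times the second coordinate from the third. By (4.4), the third components of the tangent vectors become $O(\beta^3\|\tau_1\|+\delta\ell_1)$. So $I_3\lesssim\beta^6\|\tau_1\|+\beta^3\delta\ell_1$.

Finally, the image of the arc under $G$ has convex hull of area $O(\beta(\sigma+\beta^2\kappa))$. Indeed, the image lies in a rectangle with sides $O(\beta\ell_1)$ and $O(\beta+\|C\|)$. This is enough in type II, where $\sigma\sim1$. It is also enough if $\|C\|\gg\beta$, since (3.4) then gives $\ell_1\sim\|A\|$ and $\sigma\sim\|A\|\|C\|$. Otherwise the image has diameter $O(\beta)$, and we use Lemma 2.6, noting that $\|\kappa_1\|\lesssim\kappa+\sigma$. Thus $I_1\lesssim\beta^4\delta^3(\sigma+\beta^2\kappa)$.

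In the original coordinates, Lemma 2.5 gives a body of volume at most a constant times
\[ J\Big(\alpha^{3/2}\beta^{1/2}\delta^{3/2}(\sigma+\beta^2\kappa)^{1/2}+\alpha^2\beta\,\delta\ell_1+\alpha^3\beta^3\|\tau_1\|\Big) \tag{4.9}\]
In types II and IIIa this is $O(V_Q)$, since $\ell=1$ and $\|\tau_1\|\lesssim\tau+\delta$. In type IIIb, (3.5) gives $\ell_1\lesssim\ell+\beta$. The extra term $J\alpha^2\beta^2\delta$ is the geometric mean of the third and fifth terms of (4.1), with weights $2/3$ and $1/3$. So (4.9) is again $O(V_Q)$.

\medskip
\noindent{\bf Case 2.} All remaining cases. Here $\beta\lesssim\delta^{1/2}$.

We first reduce to a graph with bounded derivatives. In types 0 and I we have $\delta\sim1$, so $\Gamma$ is already such a graph, and we put $\ell_0=1$. In types II and III, put $\ell_0=\|A\|+\delta^{1/2}\|B\|$, and choose $w_0$ where $|A|+\delta^{1/2}|B|\gtrsim\ell_0$. Shear as in Case 1, rescale $u-u_0$ by $\delta^{1/2}$, and divide the three coordinates by $\delta^{1/2}$, $\delta$ and $\delta\ell_0$. This replaces $\delta,A,B,C$ by $1$, $A/\ell_0$, $\delta^{1/2}B/\ell_0$, $C/\ell_0$.

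In every type we obtain the graph of a function $\psi(x,y)$ with bounded derivatives, such that $\nabla\psi(0)=0$ and $|D^2\psi(0)|\gtrsim1$. Its Hessian determinant $H_\psi$ and the gradient of $H_\psi$ are $O(\sigma_0)$, where $\sigma_0=\sigma/\ell_0^2\lesssim1$. The conclusion of Lemma 2.6 holds for $\nabla\psi$ with parameters $\sigma_0$ and $\kappa_0=\delta\kappa/\ell_0^2$. This is trivial in types 0 and II, where $\sigma_0\sim1$. In type I one exchanges $u$ and $v$.

Rotate so that $\psi_{xy}(0)=0$ and $|\psi_{xx}(0)|\gtrsim1$. The function $m=\psi_{xy}/\psi_{xx}$ satisfies
\[ m_y=mm_x+(H_\psi/\psi_{xx})_x/\psi_{xx} \]
So $|m(0,y)|\lesssim\sigma_0$ by Gronwall's inequality. Write $\alpha=\delta^{1/2}\alpha_0$ and $\beta=\delta^{1/2}\beta_0$, and suppose first that $\beta_0\gtrsim\sigma_0^{1/2}$. On the strip $|x|\le c\beta_0$, $|y|\le c$ we then have $|\psi_{xy}|\lesssim\beta_0$ and $|\psi_{yy}|\lesssim\beta_0^2$. Hence $|\psi_x|\lesssim\beta_0$ and $|\psi_y|\lesssim\beta_0^2$. Parametrizing the strip by $(x/\beta_0,y)$ gives $I_2,I_3\lesssim\beta_0^3$ and $I_1\lesssim\beta_0^4(\sigma_0+\kappa_0\beta_0^2)$.

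In the original coordinates, Lemma 2.5 gives a body of volume at most a constant times
\[ J\Big(\alpha^{3/2}\beta^{1/2}\delta^{3/2}(\sigma+\beta^2\kappa)^{1/2}+\alpha^2\beta\,\delta\ell_0\Big) \tag{4.10}\]
By (3.5), either $\ell_0\sim\ell$ or $\sigma_0\sim1$. In the latter case the first summand dominates the second. So (4.10) is $O(V_Q)$.

When $\alpha_0=\beta_0\sim\sigma_0^{1/2}$, (4.10) is bounded by the first term of (4.1) alone. Since $a\ge3/2$ and $b\ge1/2$, inequality (4.7) with only this term on the right persists when $\alpha$ and $\beta$ decrease. This covers $\beta_0\ll\sigma_0^{1/2}$. \qed

\medskip
The last estimate compares two rectangles $Q$ and $Q'$ in the same wedge. Primes denote quantities belonging to $Q'$. Put $d_1=|\log_2(X/X')|$ and $d_2=|\log_2(Y/Y')|$.

\begin{theorem}
There is a $c>0$ such that
\[ \|T_Qg\;T_{Q'}g'\|_{3/2}\lesssim|Q||Q'|\,(R\,J\delta\,J'\delta')^{-1/3}\|g\|_{3/2}\|g'\|_{3/2} \tag{4.11}\]
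in each of the following situations.
\begin{enumerate}
\item Both rectangles have type I, or both have type II, and $R=2^{c(d_1+d_2)}$.
\item Both have type III, $d_1$ is sufficiently large, and $R=2^{cd_1}$.
\item Both have type IIIb, $X=X'$, $Y\ge Y'$, $\ell\gg\delta^{1/2}$, and $R=\ell^2Y/Y'$.
\end{enumerate}
\end{theorem}

\noindent{\bf Proof.} By Lemma 2.2, we need simple interaction functions with $\Lambda_1\Lambda_2\gtrsim R\,|Q|L\,|Q'|L'$. Part 3 follows from (4.6), which gives $\Lambda_1=\Lambda_2=|Q|L\ell$.

In types I and II we have $|F_y|\sim Y|F_{yy}|\sim L/W$ on $U_Q$. So $|F_y|$ is comparable to a monomial with a positive power of $Y$. Thus if $d_2\gg1+d_1$ and $Y>Y'$, then
\[ |F_y(\xi)|\gtrsim2^{d_2/2}|F_y(\xi')| \tag{4.12}\]
For part 1 it is therefore enough to obtain $R=2^{cd_1}$ for all pairs, and $R=2^{d_2/2}$ when (4.12) holds with $d_2$ large.

\medskip
\noindent{\bf Case 1.} Type I.

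Let $X\ge X'$. The function $|Q|Y'(F_y(\xi')-F_y(\xi))$ is $|Q|LY'/Y$-simple in $\xi$ and $|Q|L'$-simple in $\xi'$. This gives $R=X/X'$.

If (4.12) holds, then $|F_y(\xi)-F_y(\xi')|\sim L/Y$. The second and fourth functions in (2.2) then give $\Lambda_1\Lambda_2\sim|Q||Q'|L^2Y'/Y$. So $R\sim|F_y(\xi)/F_y(\xi')|$.

\medskip
\noindent{\bf Case 2.} Type II.

Formula (4.5) is valid for every $w'$. Since $|h|\sim1$, it gives $|\nabla_w\varphi|\gtrsim1+|\Delta|\gtrsim\max(1,X'/X)^{s-1}$. So the third function in (2.2) is simple in $\xi$, with
\[ \Lambda_1=|Q|L\,(X'/X)\max(1,X'/X)^{s-1} \]
Exchanging $Q$ and $Q'$ gives a value of $\Lambda_2$, and the product gives $R=2^{(s-1)d_1}$.

If (4.12) holds, then the $x'$ derivative of $\gamma_x(\xi')\cdot\nn(\xi)$ is $F_{xx}(\xi')-k''(x')F_y(\xi)$. It has size $X'^{s-2}|F_y(\xi)|$, because $|F_{xx}(\xi')|\lesssim X'^{s-2}|F_y(\xi')|$. So we may take $\Lambda_2=|Q|X'^s|F_y(\xi)|$ instead. This gives $R\gtrsim Y|F_y(\xi)|/(Y'|F_y(\xi')|)$.

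\medskip
\noindent{\bf Case 3.} Type III, with $X\gg X'$.

Here $F_x$ and $XF_{xx}$ differ from their values at $y=0$ by $O(\eta L/X)$. Likewise, $F_y$ and $XF_{xy}$ differ from theirs by $O(\eta^4L/W)$. Put
\[ \Xi=\gamma_x(\xi)\cdot\nn(\xi')=F_x(\xi)-F_x(\xi')-(k'(x)-k'(x'))F_y(\xi') \]
Let $\Xi'$ be the same expression with $\xi$ and $\xi'$ exchanged. The first and third functions in (2.2) are $|Q'|X\Xi$ and $|Q|X'\Xi'$. We distinguish three possibilities according to (3.6).

Suppose that $d<s+n$. Then $|F_x(\xi)|\sim X^{d-1}$ and $|F_x(\xi')|\sim X'^{d-1}$. At both $\xi$ and $\xi'$ we have $X^{s-1}|F_y|\ll X^{d-1}$. This follows from the error bounds above if $d>s$, and from $F_y(0)=0$ if $d\le s$. Hence $|\Xi|\sim|\Xi'|\sim X^{d-1}$, which gives $R=(X/X')^{d-1}$.

Suppose that $d>s+n$. Then $\partial_x\Xi'$ equals $(k'(x)F_y(x,0))'$ up to a small relative error, so $|\partial_x\Xi'|\sim X^{s+n-2}$. The dominant term of $\partial_{x'}\Xi$ is $-k'(x)F_{xy}(\xi')$, so $|\partial_{x'}\Xi|\sim X^{s-1}X'^{n-1}$. This gives $R=(X/X')^{s-1}$.

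Suppose that $d=s+n$. Then $\partial_x\Xi=F_{xx}(\xi)-k''(x)F_y(\xi')$ has size $X^{d-2}$. Also $\partial_{x'}\Xi'=F_{xx}(\xi')-k''(x')F_y(\xi)$ has size $X'^{s-2}X^n$. This gives $R=(X/X')^n$.

Since $d\ge2$, $s>1$ and $n\ge1$, part 2 follows. \qed

\section{The proof of Theorem 1.1}

Statement 1 implies statement 2, and Section 1.2 shows that statement 2 implies statement 3. It remains to prove that statement 3 implies statement 1. We first express (4.7) and (4.8) as a finite set of conditions.

\begin{lemma}
If $X_0$ is small enough, there is a finite system of non-strict linear inequalities in $(1/p,1/q)$, with rational coefficients, with the following property. For each $0<X_1\le X_0$, the system holds if and only if (4.7) and (4.8) hold uniformly for the rectangles with $X\le X_1$.
\end{lemma}

\noindent{\bf Proof.} The types and parameters of Section 3 are defined by finitely many comparisons between monomials with rational exponents. So the range of $(\log X,\log Y,\log\alpha,\log\beta)$ splits into finitely many polyhedra with rational normals, on each of which $V_Q$, $J$, $\delta$ and $\tau$ are monomials or zero. By decreasing $X_0$ we discard the polyhedra on which $X$ is bounded below, and we also discard those containing no dyadic $(X,Y)$.

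On each remaining polyhedron, our inequalities say that a linear function, with coefficients affine in $(1/p,1/q)$, is bounded above. This holds exactly when the function is nonpositive on the finitely many rational generators of the recession cone. Imposing $X\le X_1$ does not change that cone. \qed

\medskip
Choose $D$ so that it is covered, up to a null set, by the rectangles of all the wedges. Assume the covering condition. By Theorem 4.2 and Lemma 5.1, (4.7) and (4.8) hold for all $Q$. From now on we use only these two inequalities and (1.5). It suffices to bound $\sum_QT_Q$ in one wedge, uniformly over finite subsums.

Call a probability vector $(\theta_1,\dots,\theta_6)$ {\it admissible} if $\sum\theta_ia_i\le a$ and $\sum\theta_ib_i\le b$. Take logarithms in (4.7) and apply linear programming duality. For each $Q$ we obtain admissible weights, vanishing where $v_i=0$, such that
\[ e_Q:=|Q|\prod_iv_i^{-\rho\theta_i}\lesssim1 \tag{5.1}\]
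We may take $\theta$ to be a vertex of the polytope of admissible weights.

The point $(1/p,1/q)$ is a convex combination of $(0,0)$, $(1,1)$ and the points $(1/p_i,1/q_i)$, in which $(1/p_i,1/q_i)$ has weight $\rho\theta_i/\rho_i$. The norm of $T_Q$ at $(0,0)$ and at $(1,1)$ is at most $|Q|$. So Theorem 4.1 and interpolation give
\[ \|T_Q\|_{L^p\to L^q}\lesssim e_Q\lesssim1 \tag{5.2}\]
We split the rectangles into finitely many classes, in each of which the type and $\theta$ are fixed, and we sum over one class.

We will use the following form of H\"older's inequality. If $1/p=t/\bar p+(1-t)/\tilde p$ with $0<t\le1$, then
\[ T_Qg\le\big(T_Q(g^{p/\bar p})\big)^t\big(T_Q(g^{p/\tilde p})\big)^{1-t} \tag{5.3}\]
The adjoint of $T_Q$ is convolution with the reflected measure, and $(p_1,q_1)$ and $(p_2,q_2)$ are self-dual. So our verifications of Lemma 2.3 will apply equally to the adjoints.

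\medskip
\noindent{\bf Case 1.} $\theta_1>0$.

For $\bS\in SL_3(\R)$ put $w_Q(\bS)=\int_{U_Q}|H|\,|\bS\nn|^{-3}$. We claim that the $r$th largest of the numbers $w_Q(\bS)$ is $O(2^{-c\sqrt r})$, uniformly in $\bS$.

The integrand is the Jacobian of the map $\xi\mapsto\omega=\bS\nn/|\bS\nn|$ into the unit sphere. By finiteness and cell decomposition, the part of $D'$ where $H\ne0$ splits into boundedly many sets on which this map is injective. On each of them, $x$ and $y$ are globally subanalytic functions of $(\bS,\omega)$.

Work in finitely many charts $(\omega_1,\omega_2)\in[-1,1]^2$ of the sphere, and apply the preparation theorem twice. On each of finitely many cells, both $x$ and $y$ are comparable to expressions of the form
\[ a_0(\bS)\,|\omega_1-t_1(\bS)|^{r_1}|\omega_2-t_2(\bS,\omega_1)|^{r_2} \]
We may assume that $|t_i|\le2$, since otherwise the corresponding factor can be absorbed in the preceding coefficient. Outside a set of area $O(2^{-j})$, both differences are at least $2^{-j}$. There $\log x$ and $\log y$ stay in boundedly many intervals of length $O(j)$. So all but $O(j^2)$ rectangles have $w_Q\lesssim2^{-j}$, which proves the claim.

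Now let $\|g\|_p=1$ and $g_0=g^{3p/4}$. By H\"older's inequality, for every $\bS$,
\[ (H^*)^{1/4}\,T_Qg_0(z)\lesssim w_Q(\bS)^{1/4}\Big(\int g_0(z-\gamma(\xi))^{4/3}|\bS\nn(\xi)|\,d\xi\Big)^{3/4} \]
Let $E_{Q,r}$ be the set of $z$ where the left side is the $r$th largest in the class, with ties broken by a fixed ordering. By the claim and (2.1),
\[ \|\chi_{E_{Q,r}}T_Qg_0\|_4\lesssim2^{-c\sqrt r}(H^*)^{-1/4} \]
Use this in (5.3) with $\bar p=4/3$ and $t=2\rho\theta_1$, and bound the other factor by interpolation as in (5.2). We get $\|\chi_{E_{Q,r}}T_Qg\|_q\lesssim2^{-c'\sqrt r}e_Q$. So part 1 of Lemma 2.3 applies.

\medskip
\noindent{\bf Case 2.} $\theta_1=0$ and $a=3/2$.

Admissibility forces $\theta_3=1$. So $\kappa\ne0$, $q\le2$ and $p'=3q'$. Put $\nu=(q-1)/3\le1/3$. Then $e_Q^q=|Q|\tilde\kappa^{-\nu}$. We first show that for each dyadic $t$,
\[ \sum_{Q:\,F_y^*\sim t}e_Q^q\lesssim1 \tag{5.4}\]
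In type III, Lemma 3.2 shows that $F_y^*$ and $\tilde\kappa$ are powers of $X$, and the first is a positive power. So only $O(1)$ values of $X$ occur in (5.4). For each of them the sum in $Y$ is geometric, with bounded terms.

In type I we have $\sigma\lesssim1/M$. Consider first the rectangles for which $Y$ is within a large constant factor of $X^s$, or for which the two largest vertex monomials of $F$ are within a large constant factor of each other. These lie within bounded distance of finitely many rays $Y=X^m$, $m>0$. Since $F_y^*$ decays geometrically along each ray, they contribute $O(1)$ terms to (5.4).

For the other rectangles of type I, $\delta=1$, $K$ is small, and $\Phi$ is close to a multiple of one monomial $u^rv^n$ with $n\ge2$. The Hessian determinant of this monomial is $rn(1-r-n)u^{2r-2}v^{2n-2}$. As $M$ is large, we must have $r=0$. So $G_u$ is small and $|G_v|\gtrsim1$. By (N2) and the analogue of (3.7) with $u$ and $v$ exchanged, $F_y^*$ and $\tilde\kappa$ are powers of $Y$. The sum in $X$ is now geometric. This proves (5.4).

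Let $\cE$ be an ellipse, and let $t_0$ be the supremum of $|\zeta_2|$ over $\zeta\in\cE$. If $\nabla f(U_Q)$ meets $\cE$ and $F_y^*\sim t$, then $t\lesssim t_0$. The intersection then lies in the convex set $\cE\cap\{|\zeta_2|\lesssim t\}$, which has area $O(|\cE|t/t_0)$. Interpolating (4.3) with the trivial bound $|Q|$ gives
\[ |\{\xi\in U_Q:\nabla f\in\cE\}|\lesssim e_Q^q\,(|\cE|t/t_0)^\nu \]
By (5.4), the sum of these bounds over the class is $O(|\cE|^\nu)$. By Lemma 2.1, $\sum T_Q$ is bounded from $L^{q'}$ to $L^{p'}$. By duality it is bounded from $L^p$ to $L^q$.

\medskip
\noindent{\bf Case 3.} $\theta_1=0$ and $a>3/2$.

Now $\rho\le1/3$, and the type is not 0. We claim that there are admissible weights $\theta^*$, depending only on $\theta$, with $\theta_1^*=0$, $\theta_2^*>0$, and
\[ e_Q^*:=|Q|\,(J\delta)^{-\rho\theta_2^*}\prod_{i\ge3}v_i^{-\rho\theta_i^*}\lesssim1 \tag{5.5}\]
If $\theta_2>0$, take $\theta^*=\theta$. Otherwise there are three possibilities, in which $\epsilon$ denotes a small positive number.

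Suppose that $\theta_i,\theta_j>0$ for some $i\in\{3,4\}$ and $j\in\{5,6\}$. Move weight $2\epsilon/3$ from $i$ and weight $\epsilon/3$ from $j$ to the index 2. The new weights are admissible, since $\frac23(a_i,b_i)+\frac13(a_j,b_j)\ge(2,1)$ in each coordinate. Also $v_i^{2/3}v_j^{1/3}\lesssim J\delta$, so (5.5) holds.

Suppose that $\theta_3+\theta_4=1$. Then $a+b\ge3$, $a>3/2$ and $b\ge a-1>1/2$. So $(a,b)=\epsilon(2,1)+(1-\epsilon)(a',b')$, where $(a',b')$ dominates a convex combination of $(a_3,b_3)$ and $(a_4,b_4)$. As $v_3\lesssim J\delta$, this gives (5.5).

Suppose that $\theta_5+\theta_6=1$. Multiply $\theta$ by $1-\epsilon$ and put weight $\epsilon$ on the index 2. These weights are admissible, and $e_Q^*=|Q|(J\tau)^{-\rho}(\tau/\delta)^{\epsilon\rho}$. This is bounded by (4.8).

This proves the claim. Now apply (5.3) to $T_Qg$ and $T_{Q'}g$ with $\bar p=3/2$ and $t=3\rho\theta_2^*$. Use Theorem 4.3 on the product of the first factors, and interpolate the estimates of Theorem 4.1 on the others. In each situation of Theorem 4.3 we obtain
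\[ \|T_Qg\,T_{Q'}g\|_{q/2}\lesssim e_Q^*e_{Q'}^*\,R^{-\rho\theta_2^*}\|g\|_p^2 \tag{5.6}\]
In types I and II this is condition 2 of Lemma 2.3, and we are done.

In type III, subdivide the class so that $\log_2X$ lies in one residue class modulo a large integer, and so that $\ell$ is zero or comparable to a fixed monomial. Then for any two rectangles, either $d_1=0$ or $d_1$ is large.

Suppose first that $\theta_2=0$, or that this monomial does not involve $Y$. By Lemma 3.2, $e_Q$ is comparable to a monomial in which the exponent of $Y$ is
\[ 1-\rho\big(\theta_2+\tfrac32\theta_3+\tfrac32\theta_4\big)\ge\tfrac12 \]
So the rectangles with $e_Q\sim2^{-j}$ split into $O(1)$ families, each having at most one rectangle for each $X$. In such a family, (5.2) and (5.6) give
\[ \|T_Qg\,T_{Q'}g\|_{q/2}\lesssim\min(2^{-2j},2^{-cd_1})\|g\|_p^2\le2^{-j}2^{-cd_1/2}\|g\|_p^2 \]
By Lemma 2.3, the sum over the family has norm $O(2^{-j/2})$. These bounds are summable in $j$.

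Suppose finally that $\theta_2>0$ and that $\ell$ contains a positive power of $Y$. The type is then IIIb. For fixed $X$, the ratio $\ell^2/\delta$ is a positive power of $Y$, and it is bounded below by (3.5). So only $O(1)$ rectangles for each $X$ fail to satisfy $\ell\gg\delta^{1/2}$. They are summed as in the last paragraph, using only (5.6) and $\|T_Q\|\lesssim1$.

For the other rectangles we have $e_Q^*=e_Q\ell^{\rho\theta_2}$. So the constant in (5.6) is $O((\ell\ell'/R)^{\rho\theta_2})$. If $d_1=0$, part 3 of Theorem 4.3 gives $\ell\ell'/R\lesssim2^{-d_2}$. If $d_1$ is large, part 2 gives $R=2^{cd_1}$, while
\[ \ell\ell'\lesssim\min(\ell/\ell',\,\ell'/\ell)\lesssim\min\big(1,\,2^{O(d_1)-d_2}\big) \]
In both cases $\ell\ell'/R\lesssim2^{-c'(d_1+d_2)}$, and Lemma 2.3 applies.

We have now bounded the sum over every class. Adding over the finitely many classes and wedges proves Theorem 1.1.

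\section{The proof of Theorem 1.2}

Consider the points $(1/p,1/q)\in[0,1]^2$ with $p\le q$ and $1/p+1/q\ge1$. Let $\mathcal P$ be the set of those that satisfy $2/q'\ge3\rho$, which is (1.5), together with the systems of Lemma 5.1 for all the wedges. Then $\mathcal P$ is defined by finitely many non-strict linear inequalities with rational coefficients, and it does not depend on $\phi$. Its points off the diagonal have $1<p<q<\infty$.

By Section 1.2, Theorem 4.2 and Lemma 5.1, every off-diagonal point of the type set with $1/p+1/q\ge1$ lies in $\mathcal P$. Section 5 shows conversely that every off-diagonal point of $\mathcal P$ lies in the type set. The type set is convex and symmetric, and it contains the diagonal. So it is the convex hull of $\mathcal P$, the reflection of $\mathcal P$, and the points $(0,0)$ and $(1,1)$. This is a closed polygon with rational vertices.

Now let $\mu$ be the surface measure of a compact real analytic surface without boundary. By analyticity, no open piece of the surface is planar. So near each point, after a rigid motion, the surface is the graph of a function satisfying our hypotheses. By compactness, $\mu$ is comparable to a finite sum of measures $\mu_j$ to which the local results apply.

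These measures are positive. Hence each of the three statements of Theorem 1.1 holds for $\mu$ if and only if it holds for every $\mu_j$. The statements are therefore equivalent for $\mu$, and the type set of $\mu$ is the intersection of finitely many closed convex polygons with rational vertices. This completes the proof of Theorem 1.2.

\section{References}

\parskip=4pt
\noindent[CDSS] M. Christ, S. Dendrinos, B. Stovall, B. Street, {\it Endpoint Lebesgue estimates for weighted averages on polynomial curves}, Amer. J. Math. {\bf 142} (2020), 1661--1731.

\noindent[DZ] S. Dendrinos, E. Zimmermann, {\it On $L^p$-improving for averages associated to mixed homogeneous polynomial hypersurfaces in $\R^3$}, J. Anal. Math. {\bf 138} (2019), 563--595.

\noindent[DM] L. van den Dries, C. Miller, {\it Geometric categories and o-minimal structures}, Duke Math. J. {\bf 84} (1996), 497--540.

\noindent[DS] L. van den Dries, P. Speissegger, {\it O-minimal preparation theorems}, in Model theory and applications, Quad. Mat. {\bf 11} (2002), 87--116.

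\noindent[FGU] E. Ferreyra, T. Godoy, M. Urciuolo, {\it The type set for homogeneous singular measures on $\R^3$ of polynomial type}, Colloq. Math. {\bf 106} (2006), 161--175.

\noindent[G1] M. Greenblatt, {\it Convolution kernels of 2D Fourier multipliers based on real analytic functions}, J. Geom. Anal. {\bf 28} (2018), 787--816.

\noindent[G2] M. Greenblatt, {\it Fourier decay and $L^p$ Sobolev smoothing for weighted hypersurface measures in $\R^3$}, preprint, arXiv:2606.30446.

\noindent[Gr1] P. Gressman, {\it Uniform sublevel Radon-like inequalities}, J. Geom. Anal. {\bf 23} (2013), 611--652.

\noindent[Gr2] P. Gressman, {\it Testing conditions for multilinear Radon--Brascamp--Lieb inequalities}, arXiv:2201.12201.

\noindent[ISS] A. Iosevich, E. Sawyer, A. Seeger, {\it On averaging operators associated with convex hypersurfaces of finite type}, J. Anal. Math. {\bf 79} (1999), 159--187.

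\noindent[LR] J.-M. Lion, J.-P. Rolin, {\it Th\'eor\`eme de pr\'eparation pour les fonctions logarithmico-exponentielles}, Ann. Inst. Fourier {\bf 47} (1997), 859--884.

\noindent[L] W. Littman, {\it $L^p$--$L^q$ estimates for singular integral operators arising from hyperbolic equations}, Proc. Sympos. Pure Math. {\bf 23} (1973), 479--481.

\noindent[O1] D. Oberlin, {\it Convolution estimates for some measures on curves}, Proc. Amer. Math. Soc. {\bf 99} (1987), 56--60.

\noindent[O2] D. Oberlin, {\it Convolution with measures on hypersurfaces}, Math. Proc. Cambridge Philos. Soc. {\bf 129} (2000), 517--526.

\noindent[PS] D. H. Phong, E. M. Stein, {\it The Newton polyhedron and oscillatory integral operators}, Acta Math. {\bf 179} (1997), 105--152.

\noindent[Sc] J. Schwend, {\it Near optimal $L^p\to L^q$ estimates for Euclidean averages over prototypical hypersurfaces in $\R^3$}, arXiv:2012.15789.

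\noindent[St] E. M. Stein, {\it Harmonic analysis on $\R^n$}, in Studies in harmonic analysis, MAA Stud. Math. {\bf 13} (1976), 97--135.

\noindent[Str] R. Strichartz, {\it Convolutions with kernels having singularities on a sphere}, Trans. Amer. Math. Soc. {\bf 148} (1970), 461--471.

\noindent[U] M. Urciuolo, {\it Convolution operators with homogeneous singular measures on $\R^3$ of polynomial type. The remainder case}, J. Inequal. Pure Appl. Math. {\bf 7} (2006).

\noindent[YC] Y. Yomdin, G. Comte, {\it Tame geometry with application in smooth analysis}, Lecture Notes in Math. {\bf 1834}, Springer, Berlin, 2004.

\end{document}
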